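\documentclass{article}

\usepackage[margin=1.1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage{algorithm}
\usepackage{algorithmic}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\zero}{\mathbf{0}}
\newcommand{\Rbb}{\mathbb{R}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\HK}{\mathrm{HK}}
\newcommand{\poly}{\mathrm{poly}}

\title{Almost-Linear Time Algorithms for the\\ Symmetric and Asymmetric Held--Karp LPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give faster approximation schemes for the Held--Karp relaxations of the traveling salesman problem, which are packing-covering LPs with exponentially many constraints. For a directed graph with $m$ arcs, we find a $(1+\eps)$-approximate solution in time $\Ot(m^{1+o(1)}/\eps)$. To our knowledge, this is the first almost-linear time algorithm for the asymmetric relaxation, even for constant $\eps$. For an undirected graph, our algorithm takes $\Ot(m/\eps)$ work and $\Ot(1/\eps)$ parallel time. This improves on the $\Ot(m/\eps^2)$ running time of Chekuri and Quanrud and on the $\Ot(1/\eps^4)$ parallel time of Koh, Weinstein and Yingchareonthawornchai. Both results follow from an accelerated method for covering constraints over an arbitrary convex set. The method maximizes $\Ot(1/\eps)$ separable concave functions over the set, depends only logarithmically on the width, and never lists the constraints. As a consequence, the cost of an optimal asymmetric tour can be estimated within a constant factor in almost-linear time.
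\end{abstract}

\section{Introduction}\label{sec:intro}

Some of the most useful packing and covering linear programs (LPs) are too large to be written down. A central example is the Held--Karp relaxation of the traveling salesman problem (TSP) \cite{DFJ54,HK70}. It is the standard lower bound against which tours are measured, and the starting point of the strongest approximation algorithms for symmetric and asymmetric TSP \cite{TV24}.

In its textbook form the relaxation is a mixed packing-covering LP: degrees and total cost are bounded from above, and every cut is bounded from below. We use a form that applies directly to a sparse graph $G=(V,E)$ with edge costs $c$:
\begin{equation}\label{eq:hk}
\HK=\min\{c^Tx \mid x\in\CC,\ x(\delta(S))\ge 2\text{ for all }\emptyset\ne S\subsetneq V\}.
\end{equation}
Here $\delta(S)$ is the set of edges with exactly one end in $S$, regardless of direction. If $G$ is undirected, $\CC$ is the nonnegative orthant. If $G$ is directed, $\CC$ is the cone of nonnegative circulations. In both cases $\HK$ equals the value of the textbook LP on the shortest-path metric of $G$ \cite{TV24}.

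For explicit packing and covering LPs, acceleration has reduced the dependence on the accuracy from $1/\eps^2$ to $1/\eps$. We ask whether this gain is available for \eqref{eq:hk}, and whether the directed problem can be approximated in almost-linear time at all.

\subsection{Previous work}

Algorithms for the undirected relaxation have been based on multiplicative weights. Plotkin, Shmoys and Tardos \cite{PST95} obtained a running time of $\Ot(n^4/\eps^2)$, and Garg and Khandekar (see \cite{Kha04}) obtained $\Ot(m^2/\eps^2)$. Chekuri and Quanrud \cite{CQ17} reached $\Ot(m/\eps^2)$ by combining multiplicative weights with Karger's minimum cut algorithm \cite{Kar00}. Koh, Weinstein and Yingchareonthawornchai \cite{KWY25} gave a parallel algorithm with $\Ot(m/\eps^4)$ work and $\Ot(1/\eps^4)$ parallel time. Klein and Young \cite{KY15} showed that a factor $1/\eps^2$ is inherent for general Dantzig--Wolfe-type methods, which use only a linear optimization oracle.

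The directed relaxation is solvable in polynomial time, but the algorithms of \cite{CQ17,KWY25} do not handle flow conservation. We know of no earlier approximation scheme for it that runs in time $o(mn)$.

Among accelerated methods, those of Allen-Zhu and Orecchia \cite{AO19} and Wang, Rao and Mahoney \cite{WRM16} solve pure packing and covering LPs in time $\Ot(\mathrm{nnz}/\eps)$. They update one coordinate at a time and need the matrix explicitly. Boob, Sawlani and Wang \cite{BSW19} applied Sherman's area convexity \cite{She17} to mixed packing-covering LPs. Their method takes $\Ot(w/\eps)$ iterations, where $w$ is the largest number of nonzeros in a constraint. For cut constraints, $w$ can be $\Theta(m)$. Chen, Graur and Sidford \cite{CGS25} extended area convexity to a convex domain $K$ accessed through separable convex optimization, with an iteration count proportional to $\max_{x\in K}\|Ax\|_\infty/\eps$. More recently, Kolmogorov \cite{Kol26} gave width-dependent $1/\eps^2$ bounds for mixed constraints with linear oracles, and Diakonikolas and Kornowski \cite{DK26} studied the oracle complexity of packing and covering LPs.

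\subsection{Our contributions}

We answer both questions. Throughout, $G$ is connected (strongly connected, if directed), it has $n\ge2$ vertices and $m$ edges, and its costs are integers in $[1,U]$. The notation $\Ot$ hides powers of $\log(mU/\eps)$.

\begin{theorem}\label{thm:main}
For $\eps\in(0,1)$, there is a randomized algorithm that, with high probability, returns a feasible solution of \eqref{eq:hk} of cost at most $(1+\eps)\HK$.
\begin{enumerate}
\item If $G$ is undirected, it performs $\Ot(m/\eps)$ work in $\Ot(1/\eps)$ parallel time.
\item If $G$ is directed, it runs in time $\Ot(m^{1+o(1)}/\eps)$.
\end{enumerate}
\end{theorem}

Table~\ref{tab:runtimes} places these bounds next to the earlier ones.

\begin{table}[htb]
\centering
\caption{$(1+\eps)$-approximation of the Held--Karp LP with polynomially bounded costs.}
\label{tab:runtimes}
\smallskip
\renewcommand{\arraystretch}{1.25}
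\begin{tabular}{c|c|c|c}
 & \textbf{Parallel Runtime} & \textbf{Total Work} & \textbf{Graph}\\ \hline\hline
Plotkin, Shmoys and Tardos \cite{PST95} & & $\Ot(n^4\eps^{-2})$ & undirected\\ \hline
Garg and Khandekar \cite{Kha04} & & $\Ot(m^2\eps^{-2})$ & undirected\\ \hline
Chekuri and Quanrud \cite{CQ17} & & $\Ot(m\eps^{-2})$ & undirected\\ \hline
Koh et al.\ \cite{KWY25} & $\Ot(\eps^{-4})$ & $\Ot(m\eps^{-4})$ & undirected\\ \hline
This paper & $\Ot(\eps^{-1})$ & $\Ot(m\eps^{-1})$ & undirected\\ \hline
This paper & & $\Ot(m^{1+o(1)}\eps^{-1})$ & directed\\ \hline
\end{tabular}
\end{table}

The main tool is the following theorem. The two kinds of access it uses are defined in Section~\ref{sec:notation}.

\begin{theorem}\label{thm:cover}
Let $A\in\Rbb_+^{N\times m}$ have row sums at most $M$, where $M\ge3$. Let $K\subseteq[0,1]^m$ be nonempty, compact and convex, and let $\eps\in(0,1)$. There is a deterministic algorithm that either finds $x\in K$ with $Ax\ge(1-\eps)\one$, or correctly reports that no $x\in K$ satisfies $Ax\ge\one$. It takes
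\[
O\!\left(\eps^{-1}\log M\,\log(NM)\right)
\]
iterations, each making two calls to a separable oracle for $K$ and computing $O(1)$ exponential products with $A$. The oracle's coefficients are at most $\poly(NM/\eps)$, and accuracy $1/\poly(NM/\eps)$ suffices for both operations.
\end{theorem}

Packing constraints and equations are placed in $K$, so they hold exactly. Theorem~\ref{thm:cut} below specializes this to cuts: the minimum cut can be approximately maximized over any convex set of edge weights with $\Ot(1/\eps)$ oracle calls. Appendix~\ref{sec:tsp} derives Theorem~\ref{thm:main} and the estimate of the optimal asymmetric tour. We do not address rounding the fractional solution to a tour.

\section{Notation and Definitions}\label{sec:notation}

We write $\one$ for an all-ones vector, $\circ$ for the entrywise product, and $\ee$ for Euler's number. Powers and $\exp$ act on vectors entrywise. For edge weights $x\ge\zero$, let
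\[
\lambda(x)=\min_{\emptyset\ne S\subsetneq V}x(\delta(S)).
\]
A cut \emph{2-respects} a spanning tree if it contains at most two edges of the tree. A point $q\in K$ is a \emph{$\zeta$-maximizer} of $F$ over $K$ if $F(q)\ge\max_K F-\zeta$. ``With high probability'' means with failure probability at most $(mU/\eps)^{-k}$, for any fixed $k$ of our choice.

\begin{definition}\label{def:oracle}
A \emph{separable oracle} for $K\subseteq\Rbb_+^m$ receives $\rho\in(0,\frac12]$, an accuracy $\zeta>0$, and coefficients $g,b,h\in\Rbb_+^m$. It returns a $\zeta$-maximizer over $K$ of
\[
\sum_{j=1}^m\left(g_j(b_j+x_j)^{1-\rho}+h_jx_j\right).
\]
\end{definition}

By a change of variables, an oracle for $K$ also serves as one for $b'+\kappa K$, for any $b'\ge\zero$ and $\kappa>0$.

\begin{definition}\label{def:products}
Given $\theta,v\in\Rbb_+^m$, let $y=\exp(-A\theta)$. The \emph{exponential products} with $A$ are
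\[
\one^Ty,\qquad A^Ty,\qquad A^T(y\circ Av).
\]
Their accuracy is measured by entrywise relative error.
\end{definition}

\section{Technical overview}\label{sec:overview}

We treat \eqref{eq:hk} as an instance of the following problem.

\medskip
\noindent\fbox{\parbox{0.97\textwidth}{Given a nonnegative matrix $A$ and a convex set $K$, find $x\in K$ with $Ax\ge\one$, or report that there is none.}}
\medskip

The rows of $A$ are cuts. Up to scaling, $K=\{x\in\CC\mid c^Tx\le B\}$ for a guessed budget $B$. Maximizing a separable concave function over $K$ is elementary in the undirected case, and reduces to minimum-cost flow in the directed case.

We need a method with two properties. Its iteration count must be $\Ot(1/\eps)$. Also, its weights on the rows must be simple enough to be summed without visiting the rows, since even the near-minimum cuts can number $\Omega(n^2)$.

\subsubsection*{The overshoot barrier}

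Area convexity couples the two players by letting the row weights $y$ determine the regularizer for $x$. In \cite{BSW19} the regularizer has the shape
\[
\sum_i y_i\sum_jA_{ij}x_j\log x_j+\alpha\sum_iy_i\log y_i .
\]
For this to be convex, $\alpha$ must be of the order of the largest possible $(Ax)_i$, and $\alpha$ multiplies the number of iterations. A covering row can be oversatisfied by a large factor. For instance, a tour can cross a cut $n$ times.

We keep Sherman's idea of a regularizer weighted by $y$, but give up joint optimization over $(x,y)$. The weights are the ordinary unnormalized exponential weights, and the potential is
\[
Q=\max_{x\in K}\Big\{\sum_i y_i\,r_i(x)+h^Tx\Big\},\qquad r(x)=Ax^{1-\rho},\qquad \rho\approx1/\ln M .
\]
The vector $h$ is the sum of $A^Tw$ over the dual vectors $w$ played so far. The function being maximized is separable and concave for every $y\ge\zero$. It is also increasing in $y$. When a row is oversatisfied its weight falls sharply, and this can only lower $Q$.

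If $Ax\ge\one$ has a solution in $K$, then $Q$ is at least $\one^Ty$ plus the total dual mass played. So the weights stay bounded provided that each step raises $Q$ by at most $\one^Tw$. Suppose we play a maximizer $z$ and multiply $y_i$ by $\ee^{-\eta s_i}$, where $s_i=(Az)_i-1$. To first order, the change in $Q$ exceeds $\one^Tw$ by
\[
\sum_i s_i\big(w_i-\eta y_ir_i(z)\big).
\]
The choice $w_i=\eta y_ir_i(z)$ would make this zero. We multiply it by $\ee^{-s_i}$, as in the exponential method of multipliers \cite{TB93}, which makes every term nonpositive. This gain and the concavity of $r$ pay for all higher-order terms, with a step size $\eta=\Theta(\rho)$ that does not depend on $\eps$. Since $w$ and $z$ depend on each other, we first compute a prediction of $z$, as in dual extrapolation \cite{Nes07}.

Each weight is the exponential of a linear function of its row, times at most one more linear function. For the cuts that 2-respect a tree, sums of such weights are derivatives of a generating polynomial, which has an arithmetic circuit of size $\Ot(m)$. Finally, if we move only a small constant fraction of the way from the current solution, then only its near-minimum cuts can become violated. These cuts 2-respect a few trees.

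\section{Accelerated Covering for Held--Karp LPs}\label{sec:technical}

We first present the algorithm behind Theorem~\ref{thm:cover}, then apply it to cuts, and then supply the oracles. The proofs are in Appendices~\ref{sec:proofs} and~\ref{sec:reduction}.

\subsection{Covering over a convex set}

In the setting of Theorem~\ref{thm:cover}, put
\[
\rho=\frac1{\lceil\ln M\rceil}\le\frac12,\qquad \eta=10^{-6}\rho,\qquad
T=\Big\lceil\frac{\ln(3NM)}{\eta\eps}\Big\rceil,\qquad \zeta=\frac1{3T}.
\]
We have not optimized the constants. Write $a(x)=Ax$ and $r(x)=Ax^{1-\rho}$.

\begin{algorithm}[H]
\caption{Covering over a convex set}\label{alg:cover}
\begin{algorithmic}
\STATE Initialize $y^0=\one$ and $h^0=\zero$
\FOR{$t=0,\dots,T-1$}
\STATE $p^t\gets$ a $\zeta$-maximizer of $\langle y^t,r(x)\rangle+\langle h^t,x\rangle$ over $K$
\STATE $w^t\gets\eta\, y^t\circ r(p^t)\circ\exp(\one-Ap^t)$
\STATE $h^{t+1}\gets h^t+A^Tw^t$
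\STATE $z^t\gets$ a $\zeta$-maximizer of $\langle y^t,r(x)\rangle+\langle h^{t+1},x\rangle$ over $K$
\STATE $y^{t+1}\gets y^t\circ\exp\big(\eta(\one-Az^t)\big)$
\STATE If $\one^Ty^{t+1}>3NM$, report infeasibility and stop
\ENDFOR
\STATE Return $\frac1T\sum_{t<T}z^t$
\end{algorithmic}
\end{algorithm}

The vectors $y^t$ and $w^t$ are never stored. For the analysis, each row $i$ has its own distance between points of $[0,1]^m$:
\[
d_i(x,x')^2=\sum_jA_{ij}\Big(x_j^{(1-\rho)/2}-(x'_j)^{(1-\rho)/2}\Big)^2 .
\]

\begin{lemma}\label{lem:gadget}
For all $x,x'\in[0,1]^m$ and every row $i$:
\begin{enumerate}
\item $a_i(x)\le r_i(x)\le\ee\,(a_i(x)+1)$.
\item $\big|\sqrt{r_i(x)}-\sqrt{r_i(x')}\big|\le d_i(x,x')$ and $\big|\sqrt{a_i(x)}-\sqrt{a_i(x')}\big|\le2d_i(x,x')$.
\item $r_i(x)+r_i(x')\le2r_i\big(\frac{x+x'}2\big)-\frac\rho8d_i(x,x')^2$.
\end{enumerate}
\end{lemma}

The next inequality takes the place of area convexity. It requires no bound on the row values.

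\begin{lemma}\label{lem:row}
For all $x,z,p\in[0,1]^m$ and every row $i$, with $s=a_i(z)-1$,
\[
(\ee^{-\eta s}-1)\,r_i(x)+\eta s\,r_i(p)\,\ee^{1-a_i(p)}\ \le\ \frac\rho8\big(d_i(x,z)^2+d_i(z,p)^2\big).
\]
\end{lemma}

Summing it over the rows controls the potential.

\begin{lemma}\label{lem:potential}
Let $F_t(x)=\langle y^t,r(x)\rangle+\langle h^t,x\rangle$ and $Q_t=\max_KF_t$. Then
\[
Q_{t+1}\le Q_t+\one^Tw^t+3\zeta .
\]
\end{lemma}

Theorem~\ref{thm:cover} follows by comparing $Q_t$ with the value of $F_t$ at a feasible point.

\subsection{Cut constraints within the framework}

We use Karger's tree packing in the following form. Its application to the Held--Karp LP is due to \cite{CQ17}.

\begin{lemma}[\cite{Kar00}]\label{lem:trees}
Given edge weights $x$ and a number $0<\ell\le\lambda(x)$, one can compute $\Ot(1)$ spanning trees in $\Ot(m)$ work and $\Ot(1)$ parallel time such that, with high probability, every cut of weight at most $1.1\ell$ 2-respects one of them.
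\end{lemma}

\begin{lemma}\label{lem:circuit}
Given a spanning tree of $G$, there is a $0/1$ matrix $A$ with $n(n-1)$ rows such that every row is the indicator of a cut, and every cut that 2-respects the tree is a row. The exponential products with $A$ can be computed to relative error $1/W$ in $m\cdot\poly\log(mW)$ work and $\poly\log(mW)$ parallel time, for all $\theta,v\in[0,W]^E$.
\end{lemma}

These two lemmas let us run Algorithm~\ref{alg:cover} on the family of all cuts.

\begin{theorem}\label{thm:cut}
Let $G$ be a connected undirected multigraph, let $1\le R\le\poly(mU/\eps)$, and let $K\subseteq[0,R]^E$ be nonempty, compact and convex. There is a randomized algorithm that either finds $x\in K$ with $\lambda(x)\ge1-\eps$, or reports that $\max_K\lambda<1$. It is correct with high probability. It makes $\Ot(1/\eps)$ calls to a separable oracle for $K$, with coefficients and inverse accuracy at most $\poly(mR/\eps)$. Apart from these calls, it performs $\Ot(m/\eps)$ work in $\Ot(1/\eps)$ parallel time.
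\end{theorem}

\subsection{Implementing the separable oracle}

For directed graphs we rely on the almost-linear time minimum-cost flow algorithm.

\begin{lemma}[\cite{CKL22,BCK23}]\label{lem:mcf}
In a graph with $m$ arcs whose capacities and costs are integers of absolute value at most $W$, where $W\ge2$, an integral minimum-cost circulation can be computed deterministically in time $m^{1+o(1)}\log^2W$.
\end{lemma}

\begin{lemma}\label{lem:oracle}
Let $B\le\poly(mU/\eps)$ be a positive integer and let $K_B=\{x\in\CC\mid c^Tx\le B\}$. Consider a call to a separable oracle for $K_B$ with coefficients and inverse accuracy at most $\poly(mU/\eps)$. If $G$ is undirected, it can be answered in $\Ot(m)$ work and $\Ot(1)$ parallel time. If $G$ is directed, it can be answered in time $\Ot(m^{1+o(1)})$.
\end{lemma}

Theorem~\ref{thm:main} now follows by binary search on $B$; see Appendix~\ref{sec:tsp}.

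\appendix

\section{Proof of auxiliary results}\label{sec:proofs}

\begin{proof}[Proof of Lemma~\ref{lem:gadget}]
\emph{Part 1.} Let $t\in[0,1]$, so that $t\le t^{1-\rho}$. If $t\ge\ee^{-1/\rho}$, then $t^{1-\rho}\le\ee t$. Otherwise $t^{1-\rho}\le\ee^{1-1/\rho}\le\ee/M$. Apply this to each $x_j$, multiply by $A_{ij}$, and sum.

\emph{Part 2.} Consider the seminorm $\|u\|=(\sum_jA_{ij}u_j^2)^{1/2}$. We have $\sqrt{r_i(x)}=\|x^{(1-\rho)/2}\|$ and $\sqrt{a_i(x)}=\|x^{1/2}\|$. The first claim is the triangle inequality. The second follows in the same way, because $u\mapsto u^{1/(1-\rho)}$ is 2-Lipschitz on $[0,1]$.

\emph{Part 3.} Let $f(u)=u^{1-\rho}$ and $0\le s<t\le1$. On $(0,t]$ we have $-f''\ge\frac\rho2t^{-1-\rho}$. Hence
\[
2f\big(\tfrac{s+t}2\big)-f(s)-f(t)\ge\tfrac\rho8\,t^{-1-\rho}(t-s)^2 .
\]
Since $(s/t)^{(1-\rho)/2}\ge s/t$, we also have
\[
0\le t^{(1-\rho)/2}-s^{(1-\rho)/2}\le t^{-(1+\rho)/2}(t-s).
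\]
Combine the two bounds in each coordinate and sum with weights $A_{ij}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:row}]
Drop the index $i$. Put $d=(d_i(x,z)^2+d_i(z,p)^2)^{1/2}$ and $\varphi(q)=r(q)\ee^{1-a(q)}$. The left-hand side of the lemma is
\[
\Xi=(\ee^{-\eta s}-1)\,r(x)+\eta s\,\varphi(p).
\]
We prove $\Xi\le10^5\eta d^2$. This suffices, as $10^5\eta=\rho/10$. Note that $s\ge-1$.

\emph{Case 1: $s>64$.} Lemma~\ref{lem:gadget}(1) gives $\varphi(p)\le\ee^2(a(p)+1)\ee^{-a(p)}$. Therefore
\[
\varphi(p)\le\ee^2<8,\qquad a(p)\varphi(p)\le4+\ee<7 .
\]
By Lemma~\ref{lem:gadget}(2), $s\le a(z)\le2a(p)+8d^2$, and so $s\varphi(p)\le14+64d^2$. The same lemma gives
\[
r(x)\ge\tfrac12r(z)-d^2\ge\tfrac12a(z)-d^2\ge32-d^2 .
\]
Since $\ee^{-\eta s}-1\le-\eta/2$ and $r(x)\ge0$, we conclude that
\[
\Xi\le-\tfrac\eta2(32-d^2)+\eta(14+64d^2)\le65\eta d^2 .
\]

\emph{Case 2: $-1\le s\le64$.} We first compare $\varphi(p)$ with $\varphi(z)$. We can write $\sqrt\varphi=\psi(\sqrt a,\sqrt r)$, where $\psi(\alpha,\beta)=\beta\,\ee^{(1-\alpha^2)/2}$. By Lemma~\ref{lem:gadget}(1), the arguments lie in the convex region $\{\alpha\ge0,\ 0\le\beta\le2(\alpha+1)\}$. On this region,
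\[
|\partial_\beta\psi|\le\sqrt\ee<2,\qquad
|\partial_\alpha\psi|\le2(\alpha^2+\alpha)\ee^{(1-\alpha^2)/2}\le2\big(2\ee^{-1/2}+1\big)<4.5 .
\]
Lemma~\ref{lem:gadget}(2) then gives $|\sqrt{\varphi(p)}-\sqrt{\varphi(z)}|\le11d$. As $\varphi(z)\le\ee\,r(z)$, we obtain the first of the following bounds. The second comes directly from Lemma~\ref{lem:gadget}(2).
\begin{equation}\label{eq:diff}
|\varphi(p)-\varphi(z)|\le37\sqrt{r(z)}\,d+121d^2,\qquad
|r(x)-r(z)|\le2\sqrt{r(z)}\,d+d^2 .
\end{equation}

Since $|\eta s|\le1$, we have $\ee^{-\eta s}-1\le-\eta s+\eta^2s^2$. Using $\varphi(z)=r(z)\ee^{-s}$,
\[
\Xi/\eta\le s\big(\varphi(p)-\varphi(z)\big)+s\big(r(z)-r(x)\big)-s(1-\ee^{-s})\,r(z)+\eta s^2r(x).
\]
Put $X=|s|\sqrt{r(z)}$. By \eqref{eq:diff}, the first two terms sum to at most $39Xd+122\cdot64\,d^2$. Since $s(1-\ee^{-s})\ge s^2/(1+|s|)$, the third term is at most $-X^2/65$. Since $r(x)\le2r(z)+2d^2$ and $\eta\le10^{-6}$, the fourth is at most $X^2/130+d^2$. Altogether,
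\[
\Xi/\eta\le39Xd-\frac{X^2}{130}+7809\,d^2\le\Big(\frac{39^2\cdot130}4+7809\Big)d^2\le10^5d^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:potential}]
Write $y,p,w,z$ for $y^t,p^t,w^t,z^t$, and let $D(x,x')=\frac\rho8\sum_iy_id_i(x,x')^2$. Let $F$ be $\langle y,r(\cdot)\rangle$ plus any linear function, and let $q$ be a $\zeta$-maximizer of $F$ over $K$. By Lemma~\ref{lem:gadget}(3) and convexity of $K$, every $x\in K$ satisfies
\begin{equation}\label{eq:strong}
F(x)\le2F\big(\tfrac{x+q}2\big)-F(q)-D(x,q)\le\max_KF+\zeta-D(x,q).
\end{equation}
The point $z$ is a $\zeta$-maximizer of $F'(x)=F_t(x)+\langle w,Ax\rangle$, and $p$ is one of $F_t$. Applying \eqref{eq:strong} to both, we get for every $x\in K$ that
\[
F'(x)\le F'(z)+2\zeta-D(x,z)\le Q_t+\langle w,Az\rangle+3\zeta-D(x,z)-D(z,p).
\]
Also, $F_{t+1}(x)=F'(x)+\langle y^{t+1}-y,r(x)\rangle$. With $s_i=a_i(z)-1$, it follows that
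\begin{align*}
F_{t+1}(x)-Q_t-\one^Tw-3\zeta
&\le\sum_iy_i\Big[(\ee^{-\eta s_i}-1)r_i(x)+\eta s_i\,r_i(p)\ee^{1-a_i(p)}\Big]\\
&\qquad-D(x,z)-D(z,p).
\end{align*}
The right-hand side is nonpositive by Lemma~\ref{lem:row}. Maximize over $x$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
\emph{Correctness.} Suppose that $x^*\in K$ satisfies $Ax^*\ge\one$. Then $r(x^*)\ge\one$, so for every $t\le T$,
\[
Q_t\ge F_t(x^*)\ge\one^Ty^t+\sum_{k<t}\one^Tw^k .
\]
Since $Q_0\le NM$, Lemma~\ref{lem:potential} gives $\one^Ty^t\le NM+3T\zeta\le2NM$. Hence a report of infeasibility is correct. If the algorithm instead returns $\bar x$, then $\bar x\in K$ and
\[
\exp\big(\eta T(1-a_i(\bar x))\big)=y_i^T\le3NM
\]
for every $i$. By the choice of $T$, we have $a_i(\bar x)\ge1-\eps$. The argument also shows that the stopping test may go either way when $\one^Ty^t$ lies in $(2NM,3NM]$.

\emph{Implementation.} Store only $h^t$ and $\theta^t=\eta\sum_{k<t}z^k$. Then
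\[
y^t=\ee^{\eta t}\exp(-A\theta^t),\qquad
w^t=\eta\,\ee^{\eta t+1}\,\big(A(p^t)^{1-\rho}\big)\circ\exp\big(-A(\theta^t+p^t)\big).
\]
So $\one^Ty^t$, $A^Ty^t$ and $A^Tw^t$ are scalar multiples of exponential products. As $\langle y^t,r(x)\rangle=\sum_j(A^Ty^t)_jx_j^{1-\rho}$, both maximizations are calls to the separable oracle.

\emph{Accuracy.} Until the algorithm stops, $\one^Ty^t\le3NM$. By Lemma~\ref{lem:gadget}(1), $w^t\le8\eta y^t$. Thus $\|A^Ty^t\|_1$ and $\|h^{t+1}\|_1$ are $O(TNM^2)$. A sufficiently small relative error $1/\poly(NM/\eps)$ in the products therefore changes each objective by at most $\zeta/4$ on $K$. A $(\zeta/2)$-maximizer of the perturbed objective is then a $\zeta$-maximizer of the exact one, which is all that the analysis uses.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:trees}]
This is the sampling and tree-packing procedure of \cite{Kar00}. We recall why it covers the factor $1.1$. Cap the weights at $2\ell$, which keeps the minimum cut at least $\ell$. Random sampling gives an unweighted multigraph with $\Ot(m)$ edges in which, with high probability, every cut equals $\kappa/\ell$ times its capped weight up to a factor $1\pm0.01$, where $\kappa=\Ot(1)$. This multigraph has a fractional spanning tree packing of value at least $0.495\kappa$. A packing of value at least $0.45\kappa$ is found by $\Ot(1)$ minimum spanning tree computations \cite{PST95}, each taking $\Ot(m)$ work and $\Ot(1)$ parallel time. A cut of weight at most $1.1\ell$ has at most $1.12\kappa$ sampled edges. An average tree of the packing therefore crosses it fewer than three times, and some tree crosses it at most twice.
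\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:circuit}]
The ordering of tree edges below, and the use of range structures for 2-respecting cuts, come from minimum cut algorithms \cite{BLS20,MN20}.

\emph{The rows.} Number the tree edges $1,\dots,n-1$ so that each heavy path is consecutive. For $e\in E$, let $P_e$ be the set of indices on the tree path between the ends of $e$. It is a union of $O(\log n)$ intervals. Add a dummy index $0$ that lies in no $P_e$. For distinct $i,j\in\{0,\dots,n-1\}$, let row $(i,j)$ be the indicator of
\[
C(i,j)=\{e\in E\mid P_e\text{ contains exactly one of }i,j\}.
\]
An edge crosses a cut if and only if its tree path crosses the cut an odd number of times. So $C(i,j)$ is the unique cut whose tree edges are $\{i,j\}\setminus\{0\}$, and every 2-respecting cut has this form.

\emph{A circuit for the generating polynomial.} Let
\[
Z(\xi)=\sum_{i\ne j}\ \prod_{e\in C(i,j)}\xi_e .
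\]
Pad the index range to a power of two, and view the pairs $(i,j)$ as cells of a square grid. The cells with $e\in C(i,j)$ form the set $(P_e\times\overline{P_e})\cup(\overline{P_e}\times P_e)$. Partition this set into $O(\log^4n)$ dyadic rectangles, and give each the label $\xi_e$. Cover the diagonal and the padding by $\Ot(n)$ dyadic rectangles with label $0$. For dyadic intervals $I$ and $J$, let $\omega_{I,J}$ be the product of the labels of $I\times J$, or $1$ if it has none. Then
\[
Z=\sum_{i,j}\ \prod_{I\ni i,\ J\ni j}\omega_{I,J}.
\]
For a dyadic interval $J$ with halves $J_1,J_2$, define
\[
Z_J(i)=\big(Z_{J_1}(i)+Z_{J_2}(i)\big)\prod_{I\ni i}\omega_{I,J},
\]
where the first factor is replaced by $1$ if $J$ is a singleton. Then $Z=\sum_iZ_{J_0}(i)$, where $J_0$ is the whole range.

As a function of $i$, $Z_J$ can change only at an endpoint of an interval $I$ such that $I\times J'$ has a label for some $J'\subseteq J$. Each labeled rectangle supplies endpoints to $O(\log n)$ intervals $J$. So the functions $Z_J$ have $\Ot(m)$ constant pieces in total, and each piece needs $O(\log n)$ gates. This gives a circuit for $Z$ of size $\Ot(m)$ and polylogarithmic depth, using only additions, multiplications and nonnegative constants. It is built in $\Ot(m)$ work and $\Ot(1)$ parallel time by standard tree computations, sorting and binary search.

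\emph{The products.} Set $\xi_e=\exp(-\theta_e)$ and $y=\exp(-A\theta)$. Then
\[
Z=\one^Ty,\qquad \xi_e\,\partial_eZ=(A^Ty)_e .
\]
The polynomial $Z_v=\sum_ev_e\xi_e\,\partial_eZ$ equals $\langle Av,y\rangle$. It has a circuit of the same kind, obtained by carrying one directional derivative through each gate. Moreover,
\[
\xi_e\,\partial_eZ_v=\big(A^T(y\circ Av)\big)_e .
\]
Reverse-mode differentiation \cite{BS83} computes all partial derivatives of $Z$ and $Z_v$. It increases the size by a constant factor and, with sums arranged in balanced trees, the depth by a logarithmic factor. It introduces no subtraction.

Evaluate the resulting circuits in floating point. Without subtraction, the logarithm of the multiplicative error at most doubles at each level, apart from one new rounding. As the depth is polylogarithmic, $\poly\log(mW)$ bits suffice for both mantissas and exponents.
\end{proof}

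\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Let $F$ be the objective and $\zeta$ the requested accuracy, and put $\zeta'=\zeta/3$. Let $P=\CC\cap[0,B]^E$. Since all costs are at least $1$, we have $K_B\subseteq P$. On $P$ we have $0\le F\le W$ for a known $W\le\poly(mU/\eps)$.

\emph{Removing the budget.} Suppose we can compute a $\zeta'$-maximizer $x(\mu)$ of $F(x)-\mu c^Tx$ over $P$. If $c^Tx(0)\le B$, return $x(0)$. Otherwise, note that $\mu=(W+\zeta')/B$ gives $c^Tx(\mu)\le B$, by comparison with $\zero\in P$. Bisection then finds, in $\Ot(1)$ steps, values $0\le\mu_1<\mu_2\le\mu_1+\zeta'/B$ whose solutions satisfy $c^Tx_1>B\ge c^Tx_2$. For every $x\in K_B$ and $k\in\{1,2\}$,
\[
F(x_k)\ge F(x)+\mu_k(c^Tx_k-B)-\zeta' .
\]
Choose $\kappa\in[0,1]$ so that $\kappa x_1+(1-\kappa)x_2$ has cost exactly $B$. Then
\[
\kappa F(x_1)+(1-\kappa)F(x_2)\ge F(x)-(\mu_2-\mu_1)B-\zeta'\ge F(x)-2\zeta' .
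\]
Round $\kappa$ down to a multiple of a power of two that is at most $\zeta'/W$. The combination stays in $K_B$, and by concavity it is a $\zeta$-maximizer.

It remains to maximize $\sum_ef_e(x_e)$ over $P$. Each $f_e$ is concave. Since $\rho\le\frac12$, there is a $W'\le\poly(mU/\eps)$ with $|f_e(s)-f_e(t)|\le W'|s-t|^{1/2}$ whenever $|s-t|\le1$.

\emph{Undirected graphs.} Here $P$ is a box. The coordinates are maximized independently and in parallel, by bisection on the derivative.

\emph{Directed graphs.} We use piecewise-linear refinement, in the spirit of \cite{HS90}. Let $\gamma\le1$ be a power of two with $mW'\sqrt\gamma+5\gamma\le\zeta'$ and $1/\gamma\le\poly(mU/\eps)$. Call a point of $P$ a \emph{grid point} if its entries are multiples of $\gamma$. By the integrality of circulations, every point of $P$ is within $\gamma$ of some grid point in all coordinates. So the best grid point $x^\circ$ is within $mW'\sqrt\gamma$ of the optimal value.

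Given a grid point $x$, let $\hat f_e$ interpolate $f_e$ linearly between the breakpoints $0$, $B$, $x_e$, and those of the points $x_e\pm2^k\gamma$, $k\ge0$, that lie in $[0,B]$. Then $\hat f_e$ is concave and $\hat f_e\le f_e$. We claim that
\begin{equation}\label{eq:half}
\hat f_e\big(\tfrac{x_e+x_e^\circ}2\big)\ge\tfrac12\big(f_e(x_e)+f_e(x_e^\circ)\big).
\end{equation}
This is clear if $x_e=x_e^\circ$. Otherwise there is a breakpoint $u=x_e+\kappa(x_e^\circ-x_e)$ with $\kappa\in[\frac12,1]$. Concavity of $f_e$ gives $\hat f_e(u)\ge(1-\kappa)f_e(x_e)+\kappa f_e(x_e^\circ)$, and concavity of $\hat f_e$ between $x_e$ and $u$ gives \eqref{eq:half}.

Maximizing $\sum_e\hat f_e$ over $P$ is a minimum-cost circulation problem with one parallel arc for each linear piece, so with $\Ot(m)$ arcs. Computing the slopes to precision $\gamma/(mB)$ changes the objective by at most $\gamma$. After scaling, all data are integers bounded by $\poly(mU/\eps)$. Lemma~\ref{lem:mcf} returns a grid point. By \eqref{eq:half}, its gap to $x^\circ$ is at most half the gap of $x$, plus $2\gamma$. Starting from $x=\zero$, the gap falls to $5\gamma$ after $\Ot(1)$ rounds.
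\end{proof}

\section{Proof of constraint reduction for the cut problem}\label{sec:reduction}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
Put $\ell_0=\eps/(2m)$ and $K'=K+\ell_0\one\subseteq[0,2R]^E$. Every point of $K'$ has $\lambda\ge\ell_0$, because $G$ is connected. It suffices to find a point of $K'$ with $\lambda\ge1-\eps/2$, since subtracting $\ell_0\one$ lowers each cut by at most $\eps/2$.

We work in phases, maintaining $x^j\in K'$ and a number $\ell_j\le\lambda(x^j)$. The point $x^0$ is obtained from any oracle call. Let $\eps'=\eps/200$. While $\ell_j<1-\eps/2$, do the following.
\begin{enumerate}
\item Apply Lemma~\ref{lem:trees} to $x^j$ and $\ell_j$. Stack the matrices of Lemma~\ref{lem:circuit} for the resulting trees into one matrix $A_j$.
\item Put $\tau_j=\min\{1.04\,\ell_j,\ 0.95\,\ell_j+0.05\}$ and $K_j=0.95\,x^j+0.05\,K'\subseteq K'$.
\item Apply Theorem~\ref{thm:cover}, with accuracy $\eps'$, to the set $K_j/(2R)$ and the matrix $(2R/\tau_j)A_j$. If it reports infeasibility, report that $\max_K\lambda<1$.
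\item Otherwise it yields $x^{j+1}\in K_j$ with $A_jx^{j+1}\ge(1-\eps')\tau_j\one$. Put $\ell_{j+1}=(1-\eps')\tau_j$.
\end{enumerate}

\emph{Correctness.} Assume that every call to Lemma~\ref{lem:trees} succeeds. If some point of $K$ has $\lambda\ge1$, then so does some $x^*\in K'$. In the point $0.95x^j+0.05x^*\in K_j$, every cut has weight at least $0.95\ell_j+0.05\ge\tau_j$. Thus a report in step 3 is correct.

A cut that is not a row of $A_j$ has weight more than $1.1\ell_j$ in $x^j$. Since $x^{j+1}\ge0.95x^j$, it has weight at least $1.045\ell_j\ge\tau_j$ in $x^{j+1}$. Together with step 4, this gives $\lambda(x^{j+1})\ge\ell_{j+1}$.

\emph{Number of phases.} If $\tau_j=1.04\ell_j$, then $\ell_{j+1}\ge1.03\ell_j$. Otherwise, since $\eps'\le(1-\ell_j)/100$,
\[
1-\ell_{j+1}\le0.95(1-\ell_j)+\eps'\le0.96(1-\ell_j).
\]
In both cases $\ell_{j+1}>\ell_j$, so there are $O(\log(m/\eps))$ phases.

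\emph{Cost of a phase.} The matrix has $N=\Ot(n^2)$ rows. As $\tau_j\ge\ell_0$, we can take $M=4Rm^2/\eps$. So Theorem~\ref{thm:cover} takes $\Ot(1/\eps)$ iterations. Each of its oracle calls is a call to the oracle for $K$, by the remark after Definition~\ref{def:oracle}. Each exponential product takes $\Ot(m)$ work and $\Ot(1)$ parallel time by Lemma~\ref{lem:circuit}.
\end{proof}

\section{Application to the Traveling Salesman problem}\label{sec:tsp}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiply all costs by $\lceil1/\eps\rceil$. A feasible solution has total weight at least $2$, so now $\HK\ge2/\eps$. Some closed walk with at most $n^2$ edges visits every vertex, and its vector of edge multiplicities is feasible. Hence $\HK\le B_{\max}:=n^2U\lceil1/\eps\rceil$.

For a positive integer $B\le B_{\max}$, apply Theorem~\ref{thm:cut} with accuracy $\eps/4$ to the set $\frac12K_B\subseteq[0,B]^E$ and the undirected multigraph underlying $G$. Use the oracle of Lemma~\ref{lem:oracle}. With high probability, the run either correctly reports $\HK>B$, or yields $x\in K_B$ with $\lambda(x)\ge2(1-\eps/4)$. We call the second outcome a success.

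The run at $B_{\max}$ succeeds, and $\HK>1$. Binary search therefore finds, in $\Ot(1)$ runs, a success at some $B$ with $B-1<\HK$. Let $x$ be its solution, and output $x/(1-\eps/4)$. This vector lies in the cone $\CC$, gives every cut weight at least $2$, and has cost at most
\[
\frac{\HK+1}{1-\eps/4}\le\frac{1+\eps/2}{1-\eps/4}\,\HK\le(1+\eps)\HK .
\]

In total there are $\Ot(1/\eps)$ oracle calls, and the stated bounds follow from Theorem~\ref{thm:cut} and Lemma~\ref{lem:oracle}. The oracle returns dyadic vectors with $\Ot(1)$ bits per entry. The later averaging and mixing steps can be done exactly, and add $\Ot(1)$ bits in each of the $\Ot(1)$ phases. In particular, flow conservation holds exactly.
\end{proof}

Let $\mathrm{OPT}$ be the least cost of a closed walk that visits every vertex of a directed graph $G$. Traub and Vygen \cite{TV22} proved that $\HK\le\mathrm{OPT}\le22\,\HK$. Dividing the cost of our solution by $1+\eps$ gives the following.

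\begin{corollary}
Fix $\eps>0$. Given a strongly connected directed graph with polynomially bounded positive integer costs, one can compute in time $m^{1+o(1)}$ a number $L$ such that, with high probability,
\[
L\le\mathrm{OPT}\le22(1+\eps)L .
\]
\end{corollary}

\end{document}
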